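\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathcal{D}}

\title[Unique Heegaard splittings of distance exactly $n$]{3-manifolds whose only irreducible Heegaard splitting has distance exactly $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 2$ and $g\geq 2$, we construct closed 3-manifolds which have a genus-$g$ Heegaard surface of distance exactly $n$, and in which every other Heegaard surface, of arbitrary genus, is a stabilization of this one. This answers a question of Hempel. It also gives closed hyperbolic 3-manifolds of every Heegaard genus $g\geq 2$ for which the analogue of Waldhausen's uniqueness theorem for the 3-sphere holds.
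\end{abstract}

\maketitle

\section{Introduction}

A closed surface $\Sigma$ in a closed orientable 3-manifold $M$ is a {\it Heegaard surface} if it divides $M$ into two handlebodies $V$ and $W$. Hempel \cite{He} measured the complexity of the splitting $V\cup_\Sigma W$ by its {\it distance} in the curve complex of $\Sigma$, and proved that the distance can be arbitrarily large. Ido, Jang and Kobayashi \cite{IJK} and Qiu, Zou and Guo \cite{QZG} showed that every integer $n\geq 2$ is attained in every genus $g\geq 2$. These results describe one splitting of $M$. Hempel asked whether the distance can be large for all irreducible splittings of $M$ at once.

\medskip
\noindent
{\bf Question} (\cite{He})
For each $n\geq 3$, is there a closed orientable 3-manifold which has no irreducible Heegaard splitting of distance less than $n$?
\medskip

He asked the same for splittings of minimal genus. That version was settled by Scharlemann and Tomova \cite{ST}: if $\Sigma$ has distance $d$, then every Heegaard surface of genus less than $d/2$ is isotopic to $\Sigma$ or to a stabilization of $\Sigma$. The restriction on the genus is necessary, since Johnson \cite{Jo} found manifolds with a splitting of large distance and a second unstabilized splitting. Thus the Question requires control of Heegaard surfaces of all genera.

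A classification in all genera is known for special manifolds, such as the 3-sphere \cite{W1}, lens spaces \cite{BO}, products of a surface and a circle \cite{Sc}, and 2-bridge knot exteriors \cite{Ko}. A closed non-Haken manifold has finitely many irreducible splittings \cite{Li1}, and in the hyperbolic case there is an algorithm listing them \cite{CGK}, but these theorems do not tell us when the list has a single entry. We prove the following. Heegaard surfaces are regarded as unoriented.

\begin{theorem}\label{thm-1}
For any integers $n\geq 2$ and $g\geq 2$, there are infinitely many closed orientable irreducible non-Haken 3-manifolds $M$ having a genus-$g$ Heegaard surface $\Sigma$ such that
\begin{enumerate}
\item the distance of $\Sigma$ is exactly $n$, and
\item every Heegaard surface of $M$ is isotopic to $\Sigma$ or to a stabilization of $\Sigma$.
\end{enumerate}
\end{theorem}

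The construction uses pants decompositions $P$ of the boundary of a handlebody which are {\it small}, in the sense that every incompressible surface with boundary parallel to $P$ is boundary parallel. We find them in Section \ref{sec-small}, starting from Agol's construction of small links \cite{Ag}. In Section \ref{sec-distance} we prescribe their distance from the disk set, using subsurface projections as in \cite{IJK}. We then glue two handlebodies along a common small pants decomposition, with generic twisting about its curves. In Section \ref{sec-proof}, the results on Dehn fillings from Section \ref{sec-filling} allow us to isotope a strongly irreducible Heegaard surface of any genus to a union of annuli and copies of the pairs of pants, and we show that such a surface is isotopic to $\Sigma$.

\begin{corollary}\label{cor-1}
For any integers $n\geq 3$ and $g\geq 2$, there are infinitely many closed hyperbolic 3-manifolds of Heegaard genus $g$ which have exactly one Heegaard surface of each genus $h\geq g$ up to isotopy, and whose only irreducible Heegaard splitting has distance $n$. In particular, the answer to the Question is affirmative.
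\end{corollary}

\begin{remark}
Parts (1) and (2) of Proposition \ref{prop-filling} are forms of Hatcher's theorem on boundary slopes \cite{Ha}; see also \cite{JS}. For Heegaard surfaces of fillings of a manifold with one boundary component, part (3) is due to Rieck and Sedgwick \cite{RS}; see also Bachman \cite{Ba}. We need further boundary components, so we include proofs, which use the methods of Gabai \cite{Ga} and Thompson \cite{Th}. The use of Dehn twists to produce strongly irreducible splittings goes back to Casson and Gordon, and their effect on distance is studied in \cite{Yo}. We give no explicit bound on the amount of twisting needed for Theorem \ref{thm-1}.
\end{remark}

\section{Preliminaries}\label{sec-pre}

All surfaces and 3-manifolds are compact and orientable, and $N(\cdot)$ denotes a regular neighborhood. A {\it multicurve} is a union of disjoint, pairwise non-isotopic, essential simple closed curves. An {\it incompressible surface} is a properly embedded surface, possibly disconnected, with no compressing disk and no sphere component. Disk components are allowed. Given a multicurve $\Lambda$ in the boundary of a 3-manifold, a {\it $\Lambda$-surface} is an incompressible surface each of whose boundary curves is parallel in the boundary to a component of $\Lambda$. This includes closed incompressible surfaces. We use the following theorem of Waldhausen \cite[Corollary 3.2]{W2}.

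\begin{itemize}
\item[(W)] A connected incompressible surface in $S\times[0,1]$ with boundary in $S\times\{1\}$ is parallel into $S\times\{1\}$. In particular, a connected incompressible surface in a handlebody which misses a spine is boundary parallel.
\end{itemize}

\medskip
\noindent
{\bf Heegaard splittings}

A Heegaard surface of genus at least $2$ is {\it strongly irreducible} if every compressing disk on one side meets every compressing disk on the other side. A closed manifold with such a surface is irreducible by Haken's lemma, and has Heegaard genus at least $2$ by \cite{W1,BO}. In a closed irreducible non-Haken manifold, every unstabilized Heegaard surface of genus at least $2$ is strongly irreducible \cite{CG,W1}.

\begin{lemma}\label{lem-Z}
Let $R$ be a strongly irreducible Heegaard surface of a closed manifold $M$. Let $Y\subset M$ be an irreducible submanifold containing $R$ in its interior, and suppose that $R$ compresses to both sides in $Y$. Then $R$ is a Heegaard surface of a submanifold $Z\subset Y$ such that $R$ compresses to both sides in $Z$ and $\partial Z$ is empty or incompressible in $Y$. In particular, $Y$ is not a handlebody.
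\end{lemma}

\begin{proof}
Since $M\neq S^3$, the surface $R$ does not lie in a ball. Compress $R$ maximally to each side in $Y$, and fill the resulting spheres with balls. Let $Z$ be the union of the two compression bodies obtained. By maximality, $\partial Z$ is incompressible outside $Z$. By strong irreducibility and \cite{CG}, it is incompressible in $Z$. A handlebody contains neither a closed 3-manifold nor a closed incompressible surface.
\end{proof}

\medskip
\noindent
{\bf Curve complexes and subsurface projections}

Let $\Sigma$ be a closed surface of genus $g\geq 2$. We write $d$ for the distance in its curve complex, in which two isotopy classes of essential curves are adjacent if they have disjoint representatives. If $\Sigma$ bounds a handlebody $V$, a {\it meridian} is an essential curve in $\Sigma$ bounding a disk in $V$, and $\D(V)$ is the set of meridians. The distance of $V\cup_\Sigma W$ is $d(\D(V),\D(W))$. A curve $c$ is {\it disk-busting} if $d(c,\D(V))\geq 2$. We call it {\it strongly disk-busting} if its geometric intersection number with every meridian is at least $3$.

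For an essential subsurface $X$, possibly an annulus, let $\pi_X$ be the subsurface projection, and let $d_X(x,y)$ be the diameter of $\pi_X(x)\cup\pi_X(y)$. For a multicurve $P=c_1\cup\dots\cup c_m$ and $k\in\mathbb{Z}^m$, let $\tau_P^k$ be the product of the $k_i$-th powers of the Dehn twists about the $c_i$. The first three facts below are standard \cite{MM1,MM2}.

\begin{itemize}
\item[(P1)] If every vertex of a path of length $\ell$ from $x$ to $y$ cuts $X$, then $d_X(x,y)\leq 3\ell+3$.
\item[(P2)] $d_X(x,y)$ is bounded above by a function of the intersection number of $x$ and $y$, independently of $X$.
\item[(P3)] The powers of a pseudo-Anosov map of $X$ move each curve in $X$ to infinity with respect to $d_X$. If $x$ and $y$ cross $c_i$, then $d_{N(c_i)}(x,\tau_P^k(y))\to\infty$ as $|k_i|\to\infty$, uniformly in the other entries of $k$.
\item[(P4)] If $c$ is disk-busting, then $\pi_{N(c)}(\D(V))$ is bounded \cite[Theorem 1.1]{MS}.
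\item[(P5)] If $c$ is non-separating and strongly disk-busting, and $X={\rm Cl}(\Sigma\setminus N(c))$, then $\pi_X(\D(V))$ is bounded.
\end{itemize}
For (P5), Li \cite[Theorem 1]{Li2} shows that the diameter is at most $12$ unless $V$ is an $I$-bundle with horizontal boundary $X$. In that case a vertical disk meets $c$ only twice.

\medskip
\noindent
{\bf Generic twisting}

Let $c_1,\dots,c_m$ be disjoint curves in a 3-manifold, each lying on a given surface. Let $\mu_i$ be the meridian of $N(c_i)$ and $\lambda_i$ the longitude determined by the surface. With suitable orientations, surgery on $c_i$ with slope $\mu_i+k_i\lambda_i$ amounts to cutting along the surface and regluing by the $k_i$-th power of the Dehn twist about $c_i$. We call this {\it twisting by $k$}. The slope $\lambda_i$ is again a longitude of the new solid torus.

A property holds for {\it generic} $k\in\mathbb{Z}^m$ if it holds for all but finitely many $k_m$, then for all but finitely many $k_{m-1}$ (depending on $k_m$), and so on down to $k_1$. Finitely many generic properties hold simultaneously for generic $k$, and we can find such $k$ with all entries even and as large as we wish.

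\section{Dehn fillings}\label{sec-filling}

In this section, $X$ is an irreducible 3-manifold, $T$ is a torus component of $\partial X$, and $\Lambda$ is a possibly empty multicurve in $\partial X\setminus T$. Let $X(\alpha)=X\cup U$ be the Dehn filling along a slope $\alpha$ on $T$, and let $K$ be the core of the solid torus $U$. No bound on genus is assumed in the following proposition.

\begin{proposition}\label{prop-filling}
The following hold for all but finitely many $\alpha$.
\begin{enumerate}
\item Every connected $(\Lambda\cup\alpha)$-surface in $X$ which meets $T$ is an annulus parallel into $T$.
\item If $X(\alpha)$ is irreducible, then every $\Lambda$-surface in $X(\alpha)$ can be isotoped off $K$.
\item If $R$ is a closed connected separating surface in $X(\alpha)$, and $K$ lies in a product neighborhood of $R$, then $K$ is isotopic in $X(\alpha)$ to a curve in $R$.
\end{enumerate}
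\end{proposition}

Fix a flat metric on $T$ and a triangulation of $X$ with the following properties: the edges in $T$ are straight, $\Lambda$ is normal and meets each edge at most once, and each tetrahedron has a vertex in the interior of $X$. The last property implies that, of two opposite edges of a tetrahedron, at least one is an interior edge.

Recall the description of disjoint normal curves on the boundary of a tetrahedron (see \cite{Th}). Those which are not triangles are mutually parallel. Each of these has length $4\ell$ for some $\ell\geq1$, and meets both edges of some opposite pair $\ell$ times.

An {\it $\alpha$-pattern} is a choice of disjoint normal arcs in each face, with endpoints matching along the edges, such that
\begin{itemize}
\item on the boundary of each tetrahedron, the arcs form curves of length at most $8$;
\item on $T$, they form a nonempty family normally isotopic to a family of straight curves of slope $\alpha$;
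\item on $\partial X\setminus T$, they form normally parallel copies of components of $\Lambda$.
\end{itemize}

\begin{lemma}\label{lem-pattern}
Only finitely many slopes $\alpha$ admit an $\alpha$-pattern.
\end{lemma}

\begin{proof}
The directions of the edges in $T$ divide the circle of slopes into finitely many open intervals. If the lemma fails, there are distinct slopes $\alpha,\alpha'$ in one interval, with patterns whose non-triangular curves have the same normal type on every tetrahedron. Draw both patterns with straight arcs in general position, so that their curves are straight on $T$ and disjoint on $\partial X\setminus T$.

Suppose that an arc $x$ of the first pattern crosses an arc $y$ of the second in an oriented face. Choose an edge of the face met by both. Give the crossing the sign $+1$ if $x$ precedes $y$ along this edge in the boundary orientation, and $-1$ otherwise. If there are two such edges, they give the same sign. For a closed oriented surface $S$ made of faces, let $\sigma(S)$ be the sum of the signs. Interchanging two adjacent points on an edge, one from each pattern, changes the contributions of the two neighboring faces of $S$ by opposite amounts. Thus $\sigma(S)$ is invariant under normal isotopy.

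On the boundary of a tetrahedron $\Delta$ the two patterns can be made disjoint, so $\sigma(\partial\Delta)=0$. When we sum over all tetrahedra, the interior faces cancel, and we obtain $\sigma(T)=\sigma(\partial X)=0$.

On the other hand, consider a crossing on $T$. The two arcs and an edge met by both bound a triangle, whose angle at the crossing does not contain the direction of that edge. This is therefore the angle between $\alpha$ and $\alpha'$ containing no edge direction, and the sign records whether it turns counterclockwise from $\alpha$ to $\alpha'$. Hence all crossings on $T$ have the same sign. As $\alpha\neq\alpha'$, there is at least one, a contradiction.
\end{proof}

We now discard the slopes which admit a pattern and the slopes of the edges in $T$. Discarding finitely many more, we may assume that some edge in $T$ crosses each straight closed curve of slope $\alpha$ at least twice.

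\begin{proof}[Proof of Proposition \ref{prop-filling} (1) and (2)]
Suppose that $F$ is a counterexample to (1). Make $\partial F$ straight on $T$ and normally parallel to $\Lambda$ elsewhere. There is no boundary compression of $F$ along a spanning arc of an annulus in $\partial X$ between curves of $\partial F$, since otherwise $F$ would be parallel to that annulus. Every subarc of a boundary edge between consecutive points of $\partial F$ is such a spanning arc. Hence the usual normalization procedure makes $F$ normal without moving $\partial F$. This gives an $\alpha$-pattern, a contradiction.

For (2), isotope the surface $F$ to meet $K$ minimally. Then $F\cap X$ is incompressible, since $X(\alpha)$ is irreducible. By (1), a component of $F\cap X$ meeting $T$ would be an annulus with boundary in $T$, and would give a sphere component of $F$. Hence $F\cap K=\emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-filling} (3)]
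Suppose that $K\subset R\times(0,1)$ is not isotopic into $R$. We construct an $\alpha$-pattern. Let $R_s=R\times\{s\}$. Each $R_s$ separates $X(\alpha)$ into a part above and a part below. We keep these levels fixed, and move $K$, $U$ and the triangulation together by ambient isotopies of $X(\alpha)$. Let $G$ be the 1-skeleton, let $\Gamma$ be the union of the interior edges, and put $F_s=R_s\cap X$.

Let $C$ be a 1-manifold in Morse position over an interval $J$ of levels. A {\it peak} is a component of the set of regular levels in $J$ on which $|C\cap R_s|$ takes its largest value. The {\it complexity} of $C$ over $J$ is the pair consisting of this value and the number of peaks, ordered lexicographically. We say that $K$ is {\it thin} if it has the least complexity over $(0,1)$ among the knots in $R\times(0,1)$ isotopic to it in $X(\alpha)$.

An {\it edge disk} for $F_s$ is an embedded disk $D\subset X$, transverse to $F_s$, whose boundary consists of an arc $a=D\cap G$ in the interior of an edge and an arc $b\subset F_s$, with $D\cap\partial X\subset a$. It is {\it upper} (resp.\ {\it lower}) if the interior of $a$ and a collar of $b$ in $D$ lie above (resp.\ below) $R_s$. The interior of such a disk may meet $F_s$ in circles; if it does not, the disk is {\it strict}. An upper and a lower disk are {\it independent} if they meet at most in endpoints of their arcs $a$.

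We say that a position, together with an interval $J=[s_0,s_1]$, is {\it admissible} if
\begin{itemize}
\item $K$ is thin, and $J$ lies in a peak of $K$;
\item for $s\in J$, the level $R_s$ misses the vertices and meets $U$ in meridian disks, one for each point of $K\cap R_s$, whose boundaries are normal and form a family normally isotopic to straight curves;
\item $\Gamma$ is in Morse position over $J$, with $s_0,s_1$ regular;
\item $F_{s_1}$ has a strict upper disk and $F_{s_0}$ has a strict lower disk, both on edges in $T$.
\end{itemize}

Admissible positions exist. Indeed, make $K$ thin and choose $s$ in a peak. The maximum and the minimum of $K$ at the ends of the peak give boundary compressing disks for $F_s$ above and below. Place the triangulation so that $\partial F_s$ is straight. Each annulus of $T\setminus\partial F_s$ is spanned by a subarc of an edge, so we can slide the two disks until their arcs in $T$ lie on edges. Take a short interval $J$ around $s$, remove from the disks their parts in $R\times J$, and push $\Gamma$ off what remains by finger moves into $R\times J$.

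Choose an admissible position minimizing the complexity of $\Gamma$ over $J$. Let $I$ be a peak of $\Gamma$, let $s$ be an interior point of $I$, and put $F=F_s$. The top of $I$ is either $s_1$ or the level of a maximum of $\Gamma$. In both cases, vertical extension gives a strict upper disk for $F$. Similarly, $F$ has a strict lower disk.

\begin{claim}\label{claim-thin}
The surface $F$ has no independent pair of disks. It also has no edge disk whose arc $a$ lies in $\Gamma$ and meets $F$ in its interior.
\end{claim}

\begin{proof}
Given a disk of the second kind, isotope $a$ across it to an arc near $b$, with at most one critical point. The intersection number with the levels in $I$ decreases, and no other intersection number increases. The new arc is near $R_s$, so it misses the strict disks at the ends of $J$. This contradicts minimality.

Now let $D$ and $D'$ be independent upper and lower disks, with arcs $a,b$ and $a',b'$.

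\smallskip
{\it Case 1. Both $a$ and $a'$ lie in $\Gamma$.}
Push $a$ across $D$ to just below $R_s$, and $a'$ across $D'$ to just above $R_s$. If they share an endpoint, make the resulting arc monotone. This removes the peak $I$, and we have the same contradiction.

\smallskip
{\it Case 2. Both lie in $T$.}
Extend the disks across $U$ to $K$. They allow us to isotope an arc of $K$ above $R_s$ and an arc of $K$ below $R_s$ onto arcs in $R_s$ with disjoint interiors. If these have the same two endpoints, then $K$ is isotopic into $R$. Otherwise the move of Case 1 reduces the complexity of $K$. Both are impossible.

\smallskip
{\it Case 3. One lies in $T$ and the other in $\Gamma$.}
By symmetry, suppose that $a\subset T$. Let $U'$ be the component of $U\setminus R_s$ along which $a$ runs. Choose an arc $c\subset D$ from $a$ to $b$ missing the circles of $D\cap F$; it lies above $R_s$. Slide the vertices on $\partial U'$ along $U'$ until they are near $a\cap c$. Keeping this short part of $U'$ fixed, push the rest of $U'$ across $D$ into a neighborhood of $b\cup c$ above $R_s$. These isotopies do not change $D'$ or the part of $G\cup U$ on or below $R_s$, and they turn $D$ into a strict upper disk.

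Using this strict disk, a further ambient isotopy supported above $R_s$ gives the core of $U'$ a single critical point, just above $R_s$. The complexity of $K$ has not increased, so $K$ is thin. Finally, push $a'$ across $D'$ to just above $R_s$. The new position is admissible with the interval $[s_0,s]$, and the complexity of $\Gamma$ is smaller, since the peak $I$ has disappeared. This is a contradiction.
\end{proof}

The conclusions of Claim \ref{claim-thin} persist under isotopies of $F$ through surfaces transverse to $G$. Take a generic such isotopy, starting with $F$ pushed almost entirely across its strict lower disk, and ending with $F$ pushed almost entirely across its strict upper disk. On $T$ this is a normal isotopy.

At a regular time, an arc of intersection with an interior face is {\it returning} if both ends lie on one edge. An outermost returning arc cuts off an upper or a lower disk from the face. Call the time {\it high} or {\it low} if there is such an upper or lower disk, respectively. The first time is low, the last is high, and no time is both, by Claim \ref{claim-thin}. Neither can a low time and a high time be separated by a single tangency with a face. Indeed, the intersections before and after the tangency appear simultaneously in two parallel copies of the face, and we would again obtain an independent pair. Hence there is a regular time with no returning arcs. We take $F$ in this position, and ignore its circles of intersection with the faces.

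Suppose that a curve $\gamma$ of $F\cap\partial\Delta$ has length greater than $8$, for some tetrahedron $\Delta$. It meets an interior edge at least three times. Let $x,y,z$ be consecutive points of $\gamma$ along this edge. The segments $[x,y]$ and $[y,z]$ lie on opposite sides of $\gamma$ in $\partial\Delta$. The first bounds a disk together with the arc of $\gamma$ from $x$ to $y$ missing $z$, and the second bounds a disk together with the arc from $y$ to $z$ missing $x$. Pushing these disks slightly into $\Delta$, keeping the segments fixed, gives two edge disks which meet only at $y$. If neither segment meets $F$ in its interior, they are an independent pair. Otherwise one of them is of the second kind in Claim \ref{claim-thin}. Thus no such $\gamma$ exists, and the arcs of $F$ form an $\alpha$-pattern, a contradiction.
\end{proof}

\begin{corollary}\label{cor-link}
Let $Y$ be a 3-manifold, $\Lambda\subset\partial Y$ a multicurve, and $Y_k$ the result of twisting by $k$ along a link in $Y$. Suppose that, for every $k$, the manifold $Y_k$ is irreducible and no core of the surgery is null-homotopic in $Y_k$. Then, for generic $k$, every $\Lambda$-surface in $Y_k$ can be isotoped off the cores.
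\end{corollary}

\begin{proof}
The exterior $X_j$ of the first $j$ cores is irreducible, since no core lies in a ball. It depends only on $k_{j+1},\dots,k_m$. Apply Proposition \ref{prop-filling} (2) to $X_1,X_2,\dots,X_m$ in turn.
\end{proof}

\section{Small pants decompositions}\label{sec-small}

Let $V$ be a handlebody of genus at least $2$. A pants decomposition $P$ of $\partial V$ is {\it small} if every connected $P$-surface in $V$ is boundary parallel. In particular, no curve of $P$ is a meridian, and the pairs of pants are incompressible in $V$.

Suppose that $P$ is small and that $V$ lies in a larger manifold. Then the components of any $P$-surface can be pushed across $\partial V$ one at a time, beginning with an innermost one. (If the product region of one component contains another component, then the latter has a smaller product region, by (W).) Each component becomes a copy of a subsurface of $\partial V$ made of pairs of pants of $P$ and annuli.

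\begin{lemma}\label{lem-push}
Let $V$ be a handlebody in the interior of an irreducible manifold $Y$, and let $P$ be a small pants decomposition of $\partial V$. An incompressible surface $F\subset Y$ which is disjoint from $P$ can be isotoped off $V$.
\end{lemma}

\begin{proof}
Minimize $|F\cap\partial V|$ among the surfaces isotopic to $F$ and disjoint from $P$. By innermost disk arguments, each curve of intersection is essential in $\partial V$, hence parallel to a curve of $P$, and $F\cap V$ is incompressible. Push its components out of $V$.
\end{proof}

One small pants decomposition gives rise to many others.

\begin{proposition}\label{prop-twist}
Let $P$ be a small pants decomposition of $\partial V$, and let $Q$ be any pants decomposition of $\partial V$. Then $\tau_P^k(Q)$ is small for generic $k$.
\end{proposition}

\begin{proof}
Let $V_0$ be the complement of an open collar of $\partial V$, and place a copy of $P$ on $\partial V_0$. With a suitable sign convention, twisting $(V,Q)$ by $k$ along this copy gives a pair homeomorphic to $(V,\tau_P^k(Q))$. For generic $k$, Corollary \ref{cor-link} and Lemma \ref{lem-push} show that any $Q$-surface in the twisted manifold can be isotoped off $V_0$. If connected, it is boundary parallel by (W).
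\end{proof}

We need some terminology for the first example. A {\it book} is a union of solid tori and products $Y\times[-1,1]$, where each $Y$ is a pair of pants and each annulus of $\partial Y\times[-1,1]$ is glued to a longitudinal annulus on one of the solid tori. The products are its {\it pages}, and the surfaces $Y\times\{t\}$ are {\it sheets}. A surface is in {\it book position} if it is a union of sheets and of longitudinal annuli in the solid tori. A {\it U-turn} is one of these annuli which joins two adjacent sheets of one page along the same component of $\partial Y$. A surface with a U-turn compresses in the book: take an essential arc in $Y$ with both ends on that component, and its product with the interval between the two sheets.

\begin{proposition}\label{prop-base}
Let $S$ be a sphere with $p=g+1\geq 3$ holes. The boundary of the genus-$g$ handlebody $V=S\times[0,1]$ has a small pants decomposition containing $\partial S\times\{1/2\}$.
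\end{proposition}

\begin{proof}
We use decompositions $P$ consisting of $\partial S\times\{1/2\}$ and pants decompositions of $S\times\{0\}$ and $S\times\{1\}$. Let $F$ be a connected $P$-surface, with level boundary curves. By (W), it suffices to make $F$ disjoint from a spine. This is achieved if $F$ meets some level $S\times\{t\}$ only in trivial and peripheral curves. For $p=3$ there is nothing more to prove.

Let $p=4$, and take curves in $S\times\{0\}$ and $S\times\{1\}$ whose projections to $S$ have intersection number $2$. Put $F$ in Morse position. The level curves just before and just after a critical level can be projected to disjoint curves in $S$, and disjoint essential non-peripheral curves in $S$ are parallel. If every regular level contained such a curve, then the chosen curves at the bottom and the top would be parallel. Hence $P$ is small.

We call the pair $(V,P)$ just considered a {\it block}. It is the exterior in $S^3$ of the 1-skeleton of a tetrahedron, with the meridians of the six edges. By the symmetry of the tetrahedron, we have the following.
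\begin{itemize}
\item[($*$)] Any two of the four pairs of pants of a block share exactly one curve. Their union along this curve is parallel across the block to the union of the other two.
\end{itemize}

Now let $p\geq 5$. The following sequence of pants decompositions, and the idea of pushing surfaces across blocks, are adapted from Agol \cite{Ag}. Arrange the holes of $S$ along an equator, and number the gaps between them by the integers modulo $p$. Let $\gamma_{i,j}$ be the curve meeting the equator exactly at the gaps $i$ and $j$. Regard the gaps as the vertices of a $p$-gon. Then the sides correspond to the components of $\partial S$, the diagonals to essential curves, and the triangles to pairs of pants.

Put $r=p-3$, and start with the triangulation by the diagonals $\gamma_{0,j}$ $(2\leq j\leq p-2)$. For $i=0,\dots,r-1$, and for each $i$ for $j=i+2,\dots,i+p-2$ in this order, flip $\gamma_{i,j}$ to $\gamma_{i+1,j+1}$. Perform these flips during successive disjoint intervals of $[0,1]$. This decomposes $V$ as follows. Each flip gives a block $B_{i,j}$, corresponding to the quadrilateral $(i,i+1,j,j+1)$. The rest of $V$ is a book. Its solid tori $U_{i,j}$ and its pages are the products of the annuli $N(\gamma_{i,j})$ and of the pairs of pants with the intervals during which they persist. Let $H_{i,j}$ and $C_{i,j}$ be the pages given by the triangles $(i,i+1,j)$ and $(i,j,j+1)$.

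For $0<i<r$ and $i+2\leq j\leq i+p-2$, the solid torus $U_{i,j}$ lies in the interior of $V$. The pages around it are, in cyclic order,
$$H_{i-1,j}\ (\text{left}),\qquad C_{i,j-1}\ (\text{down}),\qquad H_{i,j}\ (\text{right}),\qquad C_{i,j}\ (\text{up}).$$
Here ``down'' and ``right'' coincide if $j=i+2$, and ``left'' and ``up'' coincide if $j=i+p-2$. Twist generically along the cores of these interior solid tori, using the framings given by the levels. The result is again a product $S\times[0,1]$, and it is decomposed in the same way into a book and blocks. Let $P$ consist of $\partial S\times\{1/2\}$, the curves $\gamma_{0,j}$ at the bottom, and the curves $\gamma_{r,j}$ at the top.

By Corollary \ref{cor-link}, a connected $P$-surface $F$ can be isotoped off the interior solid tori. We may assume that it meets the other solid tori in a collar of $\partial F$. After innermost disk arguments on the pairs of pants between the blocks, it meets the blocks in incompressible surfaces, which we push out by the case $p=4$. Thus $F$ can be put in book position. Choose such a position minimizing the sum of the indices $j$, taken over the annuli of $F$ which lie in solid tori $U_{i,j}$ corresponding to diagonals. As $F$ is incompressible, it has no U-turn.

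\begin{claim}\label{claim-down}
For $0<i<r$, no annulus in $U_{i,j}$ joins a sheet of the down page to a sheet of the left or right page.
\end{claim}

\begin{proof}
An annulus joining a page to itself would give a U-turn, by taking an innermost one. Suppose that an annulus joins the down page to a different page, left or right. These two pages are adjacent in the cyclic order. Since there is no U-turn, their two sheets nearest to the block between them are joined. Push these two sheets and their annulus across that block, using ($*$).

For the left page, the block is $B_{i-1,j-1}$, and the annulus is replaced by one in $U_{i-1,j-1}$. For the right page, the block is $B_{i,j-1}$, and the annulus is replaced by one in $U_{i+1,j-1}$, which may correspond to a side. The numbers of annuli in the other solid tori do not change. In both cases the sum decreases, a contradiction.
\end{proof}

Fix $0<i<r$. At $U_{i,i+p-2}$ the up page is the left page, so Claim \ref{claim-down} shows that $C_{i,i+p-3}$ has no sheets. Descending in $j$, the claim shows that $C_{i,j}$ has no sheets for $i+1\leq j\leq i+p-3$. In particular, $H_{i,i+2}=C_{i,i+1}$ has no sheets. Moreover, for $i+2\leq j\leq i+p-3$, all annuli in $U_{i,j}$ join the left page to the right page, so $H_{i-1,j}$ and $H_{i,j}$ have equally many sheets. Applying this for $i=1,\dots,j-2$, we find that $H_{0,j}$ has no sheets for $3\leq j\leq p-2$.

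The pages $C_{0,j}$ $(1\leq j\leq p-2)$ and the solid tori $U_{0,j}$ $(2\leq j\leq p-2)$ form a collar of $S\times\{0\}$, with a neighborhood of $\partial S$ removed. The top of this collar meets the rest of the book, away from $\partial S$, only along the pages $H_{0,j}$ $(3\leq j\leq p-2)$. Hence it contains a spine of $V$ disjoint from $F$.
\end{proof}

\section{Small pants decompositions with prescribed distance}\label{sec-distance}

\begin{lemma}\label{lem-busting}
Let $P$ be small, and let $e$ be a non-separating curve of $P$ which is zero in $H_1(V;\mathbb{Z}/2)$. Then $e$ is disk-busting.
\end{lemma}

\begin{proof}
Suppose not. Cutting $V$ repeatedly along essential disks missing $e$, we reach a handlebody $V'$ of smaller genus such that $e\subset\partial V'$ and $\partial V'\setminus N(e)$ is incompressible in $V'$. It is not a ball, since $e$ is not a meridian. Push the interior of $\partial V'\setminus N(e)$ into $V'$. This gives a $P$-surface in $V$. Each of its components is parallel to a subsurface of $\partial V$ bounded by copies of $e$, that is, to $N(e)$ or to the complement of $N(e)$. The genus of the latter is too large. Hence the surface is an annulus parallel to $N(e)$, so $V'$ is a solid torus with longitude $e$. Then $e$ is nonzero in $H_1(V;\mathbb{Z}/2)$, a contradiction.
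\end{proof}

Fix a pants decomposition $P^*$ of the genus-$g$ surface consisting of non-separating curves, and a curve $c^*$ of $P^*$. A pants decomposition $P$ with a marked curve $c$ is {\it standard} if some homeomorphism takes $(P,c)$ to $(P^*,c^*)$. Any non-separating curve is the marked curve of a standard decomposition.

\begin{proposition}\label{prop-distance}
Let $V$ be a handlebody of genus $g\geq 2$. For every $a\geq 1$ there is a standard small pants decomposition $(P,c)$ of $\partial V$ such that
\begin{enumerate}
\item $d(c,\D(V))=a$, and $c$ is strongly disk-busting if $a\geq 2$;
\item every other curve of $P$ is strongly disk-busting and has distance $a+1$ from $\D(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $a$. Let $P_0$ be given by Proposition \ref{prop-base}, and let $c$ be a component of $\partial S\times\{1/2\}$. An arc in $S$ joining two other boundary components gives a non-separating meridian $q$ disjoint from $c$. Thus $d(c,\D(V))=1$.

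Extend $c\cup q$ to a pants decomposition, and apply $\tau_{P_0}^k$ with $k$ generic and all entries even. By Proposition \ref{prop-twist}, we obtain a small decomposition $P_1$ containing $c$ and $e=\tau_{P_0}^k(q)$. The curve $e$ is homologous to $q$ modulo $2$, so it is disk-busting by Lemma \ref{lem-busting}.

Choose a standard $(Q,c)$ in which all curves other than $c$ cross $e$. This is possible by applying a high power of a pseudo-Anosov map of the complement of $c$. Put $P=\tau_{P_1}^{l}(Q)$, where $l$ is generic and its entry for $e$ is large. Then $(P,c)$ is standard and small. By (P3) and (P4), the curves of $P$ other than $c$ are arbitrarily far from $\D(V)$ in the projection to $N(e)$. By (P2), they are strongly disk-busting. As they miss $c$, their distance from $\D(V)$ is $2$. This proves the case $a=1$.

Suppose that $(P,c)$ has been constructed for $a$. We extend by one step in the manner of \cite[Section 4]{IJK}. Take another curve $c'$ of $P$, and let $X={\rm Cl}(\partial V\setminus N(c'))$. The set $\pi_X(\D(V))$ is bounded by (P5). By (P3), there is a standard $(Q,c')$ such that $d_X(c,q)$ is as large as we wish for every curve $q\neq c'$ of $Q$. Put $P'=\tau_P^k(Q)$ with $k$ generic. Then $(P',c')$ is standard and small.

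Since $\tau_P^k$ fixes $c$ and $c'$, it preserves $d_X(c,\cdot)$. Thus every curve $q'\neq c'$ of $P'$ is as far as we wish from $\pi_X(\D(V))$, independently of $k$. By (P2), $q'$ is strongly disk-busting. By (P1), a path of length at most $a+1$ from $\D(V)$ to $q'$ must have a vertex missing $X$, and this vertex can only be $c'$. But a path through $c'$ has length at least $a+2$. Hence $d(q',\D(V))=a+2$, and $(P',c')$ has the required properties for $a+1$.
\end{proof}

\section{Proofs of Theorem \ref{thm-1} and Corollary \ref{cor-1}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Write $n=a+b$ with $a,b\geq 1$. Apply Proposition \ref{prop-distance} to genus-$g$ handlebodies $V$ and $W$ with the integers $a$ and $b$. Identify both boundaries with $\Sigma$ so that the two marked decompositions become the same pair $(P,c)$. Write $P=c_1\cup\dots\cup c_m$ with $c=c_m$. Change the gluing of $W$ by $\tau_P^k$, and let $M=V\cup_\Sigma W$ be the result. Since $\tau_P^k$ fixes each $c_i$, the conclusions of Proposition \ref{prop-distance} hold on both sides of $\Sigma$ for every $k$.

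Take a product neighborhood $\Sigma\times[-1,1]$, with complementary handlebodies $V_0\subset V$ and $W_0\subset W$. It is a book with solid tori $U_i=N(c_i)\times[-1,1]$. Let $\Pi\subset\Sigma$ be the union of the pairs of pants, and let $\Pi_V\subset\partial V_0$ and $\Pi_W\subset\partial W_0$ be its two copies. Put
$$E_j={\rm Cl}(M\setminus(U_1\cup\dots\cup U_j))\qquad(0\leq j\leq m).$$
The manifold $E_j$ depends only on $k_{j+1},\dots,k_m$. For $j\geq 1$, it is the union of two handlebodies along a surface which is incompressible in both, because $c_1$ is disk-busting. Hence $E_j$ is irreducible.

Let $\mathcal{B}_j$ be the finite set of exceptional slopes in Proposition \ref{prop-filling} for $X=E_j$, $T=\partial U_j$ and $\Lambda=\lambda_1\cup\dots\cup\lambda_{j-1}$. Choose $k_m,\dots,k_1$, in this order, so that the slopes $\alpha_j=\mu_j+k_j\lambda_j$ satisfy the following.
\begin{itemize}
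\item[(H1)] $\alpha_j\notin\mathcal{B}_j$.
\item[(H2)] No slope in $\mathcal{B}_j$ other than $\lambda_j$ has intersection number $1$ with $\alpha_j$.
\item[(H3)] $|k_1|$ is sufficiently large.
\end{itemize}
Each condition excludes finitely many values at each step.

\begin{claim}\label{claim-n}
The distance of $V\cup_\Sigma W$ is $n$, and $M$ is irreducible and non-Haken.
\end{claim}

\begin{proof}
There is a path of length $a+b$ from $\D(V)$ to $\D(W)$ through $c$. By (P3), (P4) and (H3), the projections of the two disk sets to $N(c_1)$ are far apart. So, by (P1), a shorter path would have a vertex disjoint from $c_1$. Such a vertex has distance at least $a$ from $\D(V)$ and at least $b$ from $\D(W)$, a contradiction. Hence the distance is $n$. In particular, $\Sigma$ is strongly irreducible, and $E_0=M$ is irreducible.

By (H1) and Proposition \ref{prop-filling} (2), a closed incompressible surface in $M$ can be isotoped into $E_1,\dots,E_m$ in turn. By Lemma \ref{lem-push}, it can then be isotoped into $W$, which is impossible.
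\end{proof}

Let $R$ be any unstabilized Heegaard surface of $M$, bounding handlebodies $A$ and $B$. By Claim \ref{claim-n} and the facts in Section \ref{sec-pre}, $R$ has genus at least $2$ and is strongly irreducible. We show that $R$ is isotopic to $\Sigma$.

\begin{claim}\label{claim-descent}
After an isotopy, either $R$ is in book position, or $R$ lies in $E_m$ and compresses to both sides in $E_m$.
\end{claim}

\begin{proof}
The surface $R$ compresses to both sides in $E_0$. Suppose that it lies in $E_{j-1}$ and compresses to both sides there. We show that it can be isotoped either to book position or to have the same property in $E_j$. Let $K$ be the core of $U_j$, and let $Z\subset E_{j-1}$ be given by Lemma \ref{lem-Z}. By Proposition \ref{prop-filling} (2), an ambient isotopy makes $\partial Z$ disjoint from $K$. If $K$ is outside $Z$, we are done.

Otherwise $K$ can be moved off the spines of the two compression bodies of $Z$, into a product neighborhood of $R$. By Proposition \ref{prop-filling} (3), an ambient isotopy of $E_{j-1}$ then moves $R$ so that $K\subset R$. If $K$ is inessential in $R$, it can be made disjoint from $R$ and from a compressing disk on each side, and we are done. So suppose that $K$ is essential in $R$, and put $R'=R\cap E_j$.

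If $R'$ has a compressing disk in $E_j$, say in $A$, push $K$ slightly into $A$. It then misses this disk and every disk in $B$, so again we are done.

Suppose that $R'$ is incompressible. It has no annulus component, so its boundary slope belongs to $\mathcal{B}_j$ by Proposition \ref{prop-filling} (1). This slope meets $\alpha_j$ once, so it is $\lambda_j$ by (H2). We may therefore apply Proposition \ref{prop-filling} (2) to isotope $R'$ into $E_{j+1},\dots,E_m$ in turn. Make $\partial R'$ disjoint from $\Pi$, and minimize $|R'\cap\Pi|$. The parts of $R'$ on the two sides of $\Pi$ are then $P$-surfaces in $V$ and $W$. Since $P$ is small on both sides, we can push them into the book, as unions of sheets and annuli. The rest of $R$ is a longitudinal annulus in $U_j$. Thus $R$ is in book position.
\end{proof}

\begin{claim}\label{claim-book}
The surface $R$ can be isotoped to book position.
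\end{claim}

\begin{proof}
We may assume that $R$ compresses to both sides in $E=E_m$. We use a standard labelling argument; compare \cite[Lemma 3.3]{BSS}. Call an essential curve in $R$ an {\it $A$-curve} if it bounds a disk in $A\cap E$, and define {\it $B$-curves} similarly. By shrinking first one compressing disk and then the other, we obtain a generic isotopy $R_t$ $(0\leq t\leq 1)$ in $E$ such that $R_0\setminus\Pi$ contains an $A$-curve and $R_1\setminus\Pi$ contains a $B$-curve. Both conditions are open in $t$. Hence, for some $t$, the set $R_t\setminus\Pi$ contains curves of both kinds or of neither kind. Take $R=R_t$.

The surface $R$ has at most one tangency with $\Pi$, a center or a saddle. Taking $\Pi_V$ and $\Pi_W$ close to $\Pi$, we may assume that $R$ is transverse to them, and meets the pages in planar surfaces with at most three boundary curves.

Suppose that $R\cap{\rm int}\,W$ contains no $A$-curve or $B$-curve. A curve of $R\cap\Pi_W$ bounding an innermost disk in $\Pi_W$ then bounds a disk in $R$. Replacing the latter disk by a copy of the former is an isotopy in $E$, and it preserves our supposition. Thus we can make all curves of $R\cap\Pi_W$ essential in $\Pi_W$. They are essential in $R$, because $\Pi_W$ is incompressible in $E$. A compressing disk for $R\cap W_0$ would now give an $A$-curve or a $B$-curve. Hence $R\cap W_0$ is a $P$-surface. The same holds with $V$ in place of $W$.

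\smallskip
{\it Case 1. Curves of both kinds miss $\Pi$.}
Every $A$-curve meets every $B$-curve, so all those which miss $\Pi$ lie on one side, say in $V$. We may assume that one of each kind lies in $V_0$. Apply the preceding paragraph to $W$. The two curves survive, and the disks they bound can be made disjoint from $\Pi_W$ by an innermost disk argument. Since $P$ is small, we can push $R\cap W_0$ into a collar of $\partial W_0$. Then $R$ compresses to both sides in the exterior of a spine of $W$, which is a handlebody. This contradicts Lemma \ref{lem-Z}.

\smallskip
{\it Case 2. No curve of either kind misses $\Pi$.}
We make both $R\cap V_0$ and $R\cap W_0$ into $P$-surfaces. The components of $R$ in the pages are now annuli or pairs of pants with essential boundary, so they are incompressible. By the case $p=3$ of Proposition \ref{prop-base}, they are boundary parallel in the pages. Hence all pieces of $R$ can be isotoped to unions of sheets and annuli.
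\end{proof}

\begin{claim}\label{claim-final}
If $R$ is in book position, then it is isotopic to $\Sigma$.
\end{claim}

\begin{proof}
Suppose not. A closed connected incompressible surface in $\Sigma\times[-1,1]$ is isotopic to $\Sigma$, so $R$ compresses in $\Sigma\times[-1,1]$, say into $B$. The exteriors of $V_0$ and $W_0$ are handlebodies. Hence Lemma \ref{lem-Z} gives the following.
\begin{itemize}
\item[($**$)] Every compressing disk for $R$ in $A$ meets both $V_0$ and $W_0$.
\end{itemize}
In particular, $V_0\cup W_0\subset A$. Let $\mathcal{A}$ be the union of the vertical annuli in the boundaries of the pages which lie in $A$ and run between consecutive sheets. These annuli cut $A$ into pieces of three kinds:
\begin{itemize}
\item products between consecutive sheets;
\item solid tori, bounded by longitudinal annuli lying alternately in $R$ and in $\mathcal{A}$;
\item the remaining part $A_0$, which contains $V_0\cup W_0$.
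\end{itemize}
Let $\Sigma_0\subset\Sigma$ be the union of the pairs of pants whose pages contain no sheet, and of the annuli $N(c_i)$ for which $R$ does not separate the top of $U_i$ from its bottom. Then $A_0$ is homeomorphic to the union of $V$ and $W$ along the possibly empty subsurface $\Sigma_0$. The cores of the annuli of $\mathcal{A}$ in $\partial A_0$ become curves in $\partial V\setminus\Sigma_0$ and $\partial W\setminus\Sigma_0$. Let $C_V\subset\partial V$ be the union of $\partial\Sigma_0$ and the cores in $\partial V$, and define $C_W$ similarly. Both consist of curves parallel to curves of $P$.

We first show that every meridian of $V$ meets $C_V$ at least three times. Since $R$ has a sheet, $\Sigma_0\neq\Sigma$. If $C_V$ were empty, then $R$ would be parallel to $\partial V_0$. So $C_V\neq\emptyset$, and the assertion follows from Proposition \ref{prop-distance}, unless $a=1$ and $C_V$ consists of copies of $c$. In that case, the connected surface $\partial V\setminus N(c)$ is not in $\Sigma_0$, so it lies in $R$. A meridian of $V$ missing $c$ then bounds a compressing disk for $R$ in $A$ which misses $W_0$, contrary to ($**$). The same argument applies to $W$ and $C_W$. In particular, $\Sigma_0$ is incompressible in $V$ and $W$, and the cores of $\mathcal{A}$ are homotopically nontrivial in all the pieces.

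Next, no essential disk in $A_0$ meets the cores of $\mathcal{A}$ in at most one point. Otherwise, take such a disk meeting $\Sigma_0$ minimally; the intersection consists of arcs. If there are none, the boundary of the disk is a meridian meeting $C_V$ or $C_W$ at most once, which is impossible. If there are some, then there are at least two outermost subdisks, and one of them misses the cores. Its boundary meets $C_V$ or $C_W$ exactly twice, so it is inessential in $\partial V$ or $\partial W$. This allows us to reduce the intersection with $\Sigma_0$, a contradiction.

Finally, choose an essential disk $D$ of the handlebody $A$ meeting $\mathcal{A}$ minimally. By the usual disk surgeries, $D\cap\mathcal{A}$ consists of spanning arcs of $\mathcal{A}$. It is nonempty, by the preceding paragraph and because the sheets and annuli of $R$ are incompressible in the pieces of the first two kinds. The boundary of an outermost subdisk of $D$ crosses the cores of $\mathcal{A}$ exactly once. This subdisk is not in $A_0$, as we have just seen. It is not in a product, whose boundary is divided by the cores into an upper and a lower half. So it is a meridian disk of one of the solid tori, and this solid torus meets $\mathcal{A}$ in just one annulus. The rest of its boundary is a U-turn of $R$, which gives a compressing disk in $A\cap(\Sigma\times[-1,1])$. This contradicts ($**$).
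\end{proof}

Every Heegaard surface is obtained from an unstabilized one by stabilizations. Thus Claims \ref{claim-n}--\ref{claim-final} prove (1) and (2).

It remains to see that we obtain infinitely many manifolds. For $x\in\D(V)$ and $y\in\D(W)$, take the supremum of $d_X(x,y)$ over the annuli $X$ cut by both curves. It is finite by (P2). Let $\nu$ be its minimum over all $x$ and $y$. By (2), the number $\nu$ depends only on the homeomorphism type of $M$. By (P3) and (P4), it tends to infinity with $|k_1|$. This completes the proof of Theorem \ref{thm-1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-1}]
Let $M$ be as in Theorem \ref{thm-1}, with $n\geq 3$. By \cite{He}, $M$ is atoroidal and not Seifert fibered, so it is hyperbolic by Perelman's geometrization theorem. By (2), it has no Heegaard surface of genus less than $g$. For $h\geq g$, each Heegaard surface of genus $h$ is isotopic to the $(h-g)$-fold stabilization of $\Sigma$, which is unique up to isotopy and is reducible when $h>g$. Hence $V\cup_\Sigma W$ is the only irreducible Heegaard splitting of $M$, and its distance is $n$.
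\end{proof}

\end{document}
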